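\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\n{\mathbf n}
\newcommand\fg{\mathfrak g}
\newcommand\fm{\mathfrak m}
\newcommand\cS{\mathcal S}
\newcommand\cC{\mathcal C}
\newcommand\cG{\mathcal G}
\newcommand\cZ{\mathcal Z}
\newcommand\Kb{\overline K}
\newcommand\pen{\mathsf p}
\newcommand\bo{\boldsymbol\omega}
\newcommand\rad{\operatorname{rad}}

\title{Uniform Ornstein--Zernike asymptotics for the near-critical\\ Ising model in a magnetic field in dimensions $d>4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

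\begin{abstract}
We consider the nearest-neighbour Ising model on $\Z^d$, $d>4$, with $\beta\le\beta_c$ and $h\ge0$. We prove that
\[
\langle\sigma_0;\sigma_x\rangle_{\beta,h}=(1+o(1))\,\frac{\mathcal F(\fm_{\beta,h}(x))}{\kappa\,\|x\|^{d-2}}
\]
when $(\beta,h)\to(\beta_c,0)$ and $x\to\infty$ at arbitrary relative speeds. Here $\kappa$ is a constant, $\fm_{\beta,h}$ is the exact rate of exponential decay, and $\mathcal F$ is the scaling function of the massive free field. The formula covers the whole crossover from critical to Ornstein--Zernike decay, and turns the bounds of Panis \cite{P26} into asymptotics valid at all large distances. The proof cuts the double random current cluster at sparse local separators, which leads to a convergent renewal equation in every dimension $d>4$.
\end{abstract}

\section{Introduction}

Close to its critical point, the Ising model should have only one large length scale, and its correlations should be described by a function of the distance measured in that scale. We determine this function above four dimensions, with or without a magnetic field.

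For a finite subgraph $H=(V,E)$ of $\Z^d$ and $\beta,h\ge0$, let $\langle\cdot\rangle_{H,\beta,h}$ be the probability measure on $\{\pm1\}^V$ with weights proportional to
\[
\exp\Big(\beta\sum_{xy\in E}\sigma_x\sigma_y+h\sum_{x\in V}\sigma_x\Big).
\]
Measures on infinite subgraphs are defined by exhaustion, and we omit $H$ when it is $\Z^d$. Let $\beta_c$ be the critical point. We always assume $\beta\le\beta_c$ and set
\[
G(x):=\langle\sigma_0;\sigma_x\rangle_{\beta,h}=\langle\sigma_0\sigma_x\rangle_{\beta,h}-M^2,\qquad M:=\langle\sigma_0\rangle_{\beta,h},\qquad \chi:=\sum_xG(x).
\]
At $(\beta_c,0)$ we write $G_c$. Since $G$ is supermultiplicative \cite{Gra}, the limit
\[
\fm(x)=\fm_{\beta,h}(x):=-\lim_{k\to\infty}\frac1k\log G(kx)
\]
exists. The \emph{mass} is $\fm(\mathbf e_1)$, and its inverse is the \emph{correlation length} $\xi$.

\medskip
\noindent\textbf{Notations.} We write $|x|$ for the sup norm, $\|x\|$ for the Euclidean norm, $[x]:=1\vee|x|$ and $\Lambda_n:=\{x\in\Z^d:|x|\le n\}$. A set $S\subset\Z^d$ is identified with the induced graph $(S,E(S))$. Positive constants $c,C$ may change from line to line. They never depend on $(\beta,h)$, which is always taken close to $(\beta_c,0)$. We write $f\asymp g$ if $cg\le f\le Cg$.

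\subsection{The near-critical regime}

Let $d>4$ and define
\[
\mathcal Q_\delta:=\big([\beta_c-\delta,\beta_c]\times[0,\delta]\big)\setminus\{(\beta_c,0)\},\qquad \ell:=(\beta_c-\beta)^{-1/2}\wedge h^{-1/3}.
\]
Building on \cite{AF,DCP}, Panis \cite[Theorem~1.1]{P26} proved that in $\mathcal Q_\delta$, for some $\delta>0$,
\begin{equation}\label{eq:panis}
G(x)\le C[x]^{2-d}e^{-c|x|/\ell}\ \text{ for all }x,\qquad G(x)\ge c[x]^{2-d}\ \text{ for }|x|\le c\ell .
\end{equation}
He deduced that $c\ell/\log\ell\le\xi\le C\ell$. That paper leaves open the scaling ansatz $G(x)\approx|x|^{2-d}\mathcal F(|x|/\xi)$.

At fixed off-critical parameters, $G$ has Ornstein--Zernike decay $|x|^{-(d-1)/2}e^{-\fm(x)}$. This is due to Campanino, Ioffe and Velenik \cite{CIV} for $h=0$ and to Ott \cite{Ott} for $h>0$. Neither result is uniform near the critical point. Uniform estimates were obtained up to constants for the planar random cluster model without field \cite{DM}. Liu and Slade \cite{LS} obtained the crossover for self-avoiding walk with $d\ge5$ and percolation with $d\ge15$, using the lace expansion. For the nearest-neighbour Ising model, that expansion is known to converge only at $h=0$ and in very high dimensions \cite{Sak}.

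\subsection{Statement of the results}

The Green function of $1-\Delta$ on $\mathbb R^d$ is $\mathbb G(x)=\|x\|^{2-d}\mathcal F(\|x\|)$, where
\[
\mathcal F(u):=\frac1{4\pi^{d/2}}\int_0^\infty t^{d/2-2}e^{-t-u^2/(4t)}\,\mathrm dt .
\]
One has $\mathcal F(0)>0$, and $\mathbb G(x)\sim\frac12(2\pi\|x\|)^{-(d-1)/2}e^{-\|x\|}$ as $x\to\infty$.

\begin{Thm}\label{thm:main}
Let $d>4$. There exists $\kappa=\kappa(d)>0$ with the following property. For every $\varepsilon>0$ there exist $\delta,n_0>0$ such that, for all $(\beta,h)\in\mathcal Q_\delta$ and $|x|\ge n_0$,
\begin{equation}\label{eq:main}
(1-\varepsilon)\frac{\mathcal F(\fm(x))}{\kappa\|x\|^{d-2}}\le\langle\sigma_0;\sigma_x\rangle_{\beta,h}\le(1+\varepsilon)\frac{\mathcal F(\fm(x))}{\kappa\|x\|^{d-2}} .
\end{equation}
Moreover, $\fm(x)=(1+o(1))\|x\|/\sqrt{\kappa\chi}$ as $(\beta,h)\to(\beta_c,0)$, uniformly in $x\ne0$.
\end{Thm}

The main step is to show that the mass is an isolated simple pole, uniformly up to the critical point. Set
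\[
L:=\sqrt{\kappa\chi},\qquad \Gamma(\zeta):=\chi\Big/\sum_xG(x)e^{\zeta\cdot x/L}\quad\text{for $\zeta\in\mathbb C^d$ near $0$}.
\]

\begin{Thm}\label{thm:pole}
Let $d>4$. There exists $\alpha>0$ such that the following holds for every compact convex neighbourhood $\mathbb K$ of $0$ in the tube $\{\zeta\in\mathbb C^d:\|\mathrm{Re}\,\zeta\|<1+\alpha\}$. If $(\beta,h)$ is close enough to $(\beta_c,0)$, then $\Gamma$ extends holomorphically to $\mathbb K$. As $(\beta,h)\to(\beta_c,0)$, it converges uniformly on $\mathbb K$ to $1-\zeta\cdot\zeta$.
\end{Thm}

\begin{Coro}
Let $d>4$. There exists $\delta>0$ such that, for all $(\beta,h)\in\mathcal Q_\delta$ and $x\in\Z^d$,
\[
\langle\sigma_0;\sigma_x\rangle_{\beta,h}\asymp[x]^{2-d}\,(1+|x|/\ell)^{(d-3)/2}\,e^{-\fm(x)},\qquad \fm(x)\asymp|x|/\ell .
\]
In particular $\xi\asymp\ell$. Moreover, $\xi^2/\chi\to\kappa$ as $(\beta,h)\to(\beta_c,0)$.
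\end{Coro}
\begin{proof}
Summing \eqref{eq:panis} gives $\chi\asymp\ell^2$. Now use Theorem \ref{thm:main} for large $x$ and \eqref{eq:panis} for bounded $x$.
\end{proof}

\begin{Rem}
(1) The rate in \eqref{eq:main} is exact. Replacing $\fm(x)$ by an asymptotic equivalent would give no control of the prefactor when $|x|/\xi$ is very large.

(2) We do not treat $d=4$ or $\beta>\beta_c$, and we obtain no rate of convergence.
\end{Rem}

\subsection{Strategy of proof}

The function $G(x)$ is the total weight of the double current clusters that join $0$ to $x$ and avoid the ghost. It is also the average of a zero-field two-point function over a random subset $\cS$ of $\Z^d$.

We first study $|x|=O(\ell)$. Penalising the cluster by its volume gives, in the scaling limit, a Riccati equation whose only admissible solutions are massive Green functions. A decoupling inequality then shows that the decay rate found at that scale persists in the environment $\cS$, up to a factor $1-\varepsilon$. This compensates for the absence of a Simon--Lieb inequality for truncated correlations.

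Removing the loss $\varepsilon$ requires an exact identity. We cut the cluster at \emph{gates}, which are small connected sets separating $0$ from $x$, and use about one gate per $L^2$ vertices. The blocks between successive cuts decay at a rate strictly larger than the mass. At each cut we keep only a bounded piece of the past, and expand the resulting error as in the lace expansion \cite{BS,HS}. The small parameter is the tail of the bubble diagram, so the expansion converges for all $d>4$. It gives a renewal equation with finitely many states. By the mixing of random currents \cite{ADC}, its kernel is asymptotically of rank one, and this yields Theorem \ref{thm:pole}.

\medskip
\noindent\textbf{Organisation of the paper.} Section \ref{sec:prelim} lists the known results that we use. Section \ref{sec:clusters} develops the cluster representation. Sections \ref{sec:limit} and \ref{sec:quenched} deal with the scaling limit and with decay in $\cS$. Blocks are introduced in Section \ref{sec:blocks}. Theorem \ref{thm:pole} is proved in Section \ref{sec:renewal}, and Theorem \ref{thm:main} in Section \ref{sec:oz}.

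\section{Preliminaries}\label{sec:prelim}

From now on $d>4$. We set $\ell=\infty$ at $(\beta_c,0)$.

\subsection{Correlation inequalities}

We use the Griffiths and GHS inequalities freely; see \cite{DC} for background. Lebowitz' inequality \cite{Leb} states that, for ferromagnets in a non-negative field,
\begin{equation}\label{eq:leb}
\langle\sigma_a\sigma_b;\sigma_u\sigma_v\rangle\le\langle\sigma_a\sigma_u\rangle\langle\sigma_b\sigma_v\rangle+\langle\sigma_a\sigma_v\rangle\langle\sigma_b\sigma_u\rangle-2\langle\sigma_a\rangle\langle\sigma_b\rangle\langle\sigma_u\rangle\langle\sigma_v\rangle .
\end{equation}
At $h=0$ we need two more. The Gaussian inequality \cite{New} bounds an even correlation by the sum over pairings of products of two-point functions. The Simon--Lieb inequality gives, for couplings at most $\beta$, a finite $S\ni0$ and $x\notin u+S$,
\begin{equation}\label{eq:SL}
\langle\sigma_u\sigma_x\rangle\le\varphi_\beta(S)\max_{v}\langle\sigma_v\sigma_x\rangle,\qquad\varphi_\beta(S):=\beta\sum_{a\in S,\,b\notin S,\,a\sim b}\langle\sigma_0\sigma_a\rangle_{S,\beta,0},
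\end{equation}
where $v$ ranges over the exterior boundary of $u+S$.

By the Messager--Miracle-Sol\'e inequalities \cite{MMS}, $G(x)$ is non-increasing in each $|x_j|$, and in $|x_i-x_j|$ at fixed $x_i+x_j$. We use them through the next lemma.

\begin{Lem}\label{lem:MMS}
If $1\le k\le|x|/(4d)$, then $x+\Lambda_{dk}$ contains a translate of $\{0,\dots,k\}^d$ on which $G\le G(x)$, and another on which $G\ge G(x)$.
\end{Lem}
\begin{proof}
Assume $x_1=|x|$ and all $x_j\ge0$. Translate by $x$ and by $(x_1-dk,(x_2-k)_+,\dots,(x_d-k)_+)$ respectively. A point of the second box is reached from $x$ by moving at most $(d-1)k$ units from the first coordinate to smaller ones, and then decreasing coordinates.
\end{proof}

\subsection{Random currents and backbones}

We use random currents with a ghost vertex $\fg$, as in \cite{A82} and \cite[Section~3]{P26}. We write $\mathbf P^{B_1,B_2}$ for the law of independent currents $\n_1,\n_2$ with sources $B_1,B_2$. An edge is \emph{open} if $\n_1+\n_2>0$ on it. The switching lemma \cite{A82,ADS} allows the two currents to live on different graphs. On the event that $x$ and $y$ are joined by open edges common to both graphs, one may add $\{x,y\}$ modulo $2$ to both source sets without changing the weight of any event depending on $\n_1+\n_2$. At $h=0$, together with Griffiths' inequality, it gives
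\begin{equation}\label{eq:finite}
\mathbf P^{B_1,B_2}_S[a\leftrightarrow z]\le\prod_{i=1,2}\frac{\langle\sigma_{B_i}\sigma_a\sigma_z\rangle_S}{\langle\sigma_{B_i}\rangle_S}\le\frac{G_c(a-z)^2}{\langle\sigma_{B_1}\rangle_S^2\langle\sigma_{B_2}\rangle_S^2},
\end{equation}
where $\sigma_B=\prod_{b\in B}\sigma_b$. The right side is summable in $z$. This tightness lets us pass to infinite volume in the cluster identities below.

We follow the conventions of \cite[Section~3]{P26} for backbones, so ghost edges are explored last. A backbone $\gamma$ has $|\gamma|$ steps and repeats no edge. All its explored edges $\overline\gamma$ touch $\gamma$. Its weight $\rho_H(\gamma)$ has the following properties \cite{AF,P26}.
\begin{enumerate}
\item[(B1)] $\rho_H(\gamma_1\circ\gamma_2)=\rho_H(\gamma_1)\rho_{H\setminus\overline{\gamma_1}}(\gamma_2)$. Given the backbone, the current off $\overline\gamma$ is a sourceless current on $H\setminus\overline\gamma$.
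\item[(B2)] The total weight $K_H(x,y)$ of the backbones from $x$ to $y$ avoiding $\fg$ satisfies $\langle\sigma_x;\sigma_y\rangle_{H,\beta,h}\le K_H(x,y)\le\langle\sigma_x\sigma_y\rangle_{H,\beta,0}$. A piece of a backbone may return to its endpoint, at most $d$ times. Allowing this changes $K_H$ by a bounded factor.
\item[(B3)] If $h=0$ and $\beta_c/2\le\beta'\le\beta$, then $\rho_{H,\beta}(\gamma)e^{-C(\beta-\beta')|\gamma|}\le\rho_{H,\beta'}(\gamma)$.
\end{enumerate}

\subsection{Near-critical estimates}

\begin{Thm}\label{thm:inputs}
\begin{enumerate}
\item[(i)] \textup{\cite{DCP}} One has $G_c(x)\asymp[x]^{2-d}$ and $\langle\sigma_0\sigma_x\rangle_{\beta,0}\le C[x]^{2-d}e^{-c\sqrt{\beta_c-\beta}|x|}$. For $\beta<\beta_c$, some $S\ni0$ of diameter at most $C(\beta_c-\beta)^{-1/2}$ satisfies $\varphi_\beta(S)\le\frac12$.
\item[(ii)] \textup{\cite{AF}} One has $M\le Ch^{1/3}\le C/\ell$.
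\item[(iii)] \textup{\cite[Proposition~4.4 and Theorem~4.5]{P26}} For every subgraph $H$ of $\Z^d$,
\[
K_H(x,y)\le\Kb(x-y),\qquad \Kb(x):=C[x]^{2-d}e^{-c|x|/\ell}.
\]
\item[(iv)] \textup{\cite[Section~5]{ADC}} Let $\beta<\beta_c$ and $h=0$. The Fourier transform $\widehat G(p)$ is non-increasing in each $|p_j|\le\pi$, while $p_1^2\widehat G(p)$ is non-decreasing in $|p_1|\le\pi$. When $p_1+p_2$ and the other coordinates are fixed, $\widehat G(p)+\widehat G(p+\pi\mathbf e_1+\pi\mathbf e_2)$ is non-increasing in $|p_1-p_2|\le\pi$. Also, $0\le\widehat G(p)\le C|p|^{-2}$ on $[-\pi,\pi]^d$.
\end{enumerate}
\end{Thm}

Write $(1+a)^{|\gamma|}=\sum_ka^k\binom{|\gamma|}k$ with $a=c\ell^{-2}$, and cut $\gamma$ at the $k$ chosen times. Since $\|\Kb\|_1\le C\ell^2$, item (iii) gives
\begin{equation}\label{eq:length}
\sum_{\gamma:x\to y}\rho_H(\gamma)e^{c|\gamma|/\ell^2}\le K^*(x-y),\qquad\|K^*\|_1\le C\ell^2,\quad\|K^*\|_2\le C,
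\end{equation}
where $K^*=\sum_ka^k(C\Kb)^{*(k+1)}$.

The last input is the mixing theorem of Aizenman and Duminil-Copin \cite{ADC}, in the form given in \cite[Section~2]{P24}.

\begin{Thm}\label{thm:mixing}
Let $h=0$, $\varepsilon>0$ and $k\ge1$. There exists $k'$ such that the following holds for $\beta$ close to $\beta_c$. Let $\mathbf P$ be $\mathbf P^{x_1y_1,\emptyset}$ or $\mathbf P^{x_1y_1,x_2y_2}$, with $x_i\in\Lambda_k$ and $y_i\notin\Lambda_{k'}$. Let $\mathcal E$ depend on the edges of $\Lambda_k$ and $\mathcal E'$ on the edges outside $\Lambda_{k'}$. Then $|\mathbf P[\mathcal E\cap\mathcal E']-\mathbf P[\mathcal E]\mathbf P[\mathcal E']|\le\varepsilon$. Moving the $y_i$ outside $\Lambda_{k'}$ changes $\mathbf P[\mathcal E]$ by at most $\varepsilon$. Moving the $x_i$ inside $\Lambda_k$ changes $\mathbf P[\mathcal E']$ by at most $\varepsilon$.
\end{Thm}

\section{Clusters and the random set $\cS$}\label{sec:clusters}

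\subsection{The cluster representation}

For finite $A\subset\Z^d$, let
\[
R(A):=\Big\langle\exp\Big(-\beta\sum_{e\cap A\ne\emptyset}\sigma_e-h\sum_{a\in A}\sigma_a\Big)\Big\rangle_{\beta,h}^2 .
\]
This is the probability that two sourceless currents vanish on every edge touching $A$, ghost edges included. The same quantity on $\Z^d\setminus J$ is $R(A\mid J):=\mathbf 1_{A\cap J=\emptyset}R(A\cup J)/R(J)$. On a set $S$ and at zero field we denote it by $R^0_S(A)$, and we put $\tau_S(x,y):=\langle\sigma_x\sigma_y\rangle_{S,\beta,0}$. Both vanish if their arguments are not in $S$. Define
\[
\psi:=C(\Kb^2+\ell^{-2}\Kb),\qquad\Psi(A,B):=\sum_{a\in A,\,b\in B}\psi(a-b),\qquad V(A):=\log\frac{R^0_{\Z^d}(A)}{R(A)},
\]
with $C$ large. In particular $\psi(0)\ge1$, and $\|\psi\|_1$ is bounded.

\begin{Lem}\label{lem:interaction}
For disjoint finite sets $A,J,J'$,
\begin{equation}\label{eq:attr}
R(A\mid J)\le R(A\mid J\cup J')\le e^{\Psi(A,J')}R(A\mid J).
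\end{equation}
The same holds for $R_S^0(A)$ and $R^0_{S\setminus J'}(A)$, with $CG_c^2$ in place of $\psi$. Moreover,
\begin{equation}\label{eq:V}
0\le V(A\cup J)-V(A)\le C\ell^{-2}|J|.
\end{equation}
\end{Lem}
\begin{proof}
Let $Z_H$ be the partition function. For distinct edges $e,e'$ of $H$,
\[
\frac{Z_{H\setminus\{e,e'\}}Z_H}{Z_{H\setminus e}Z_{H\setminus e'}}=1+\frac{\sinh^2\!\beta\;\langle\sigma_e;\sigma_{e'}\rangle_H}{\langle e^{-\beta\sigma_e}\rangle_H\langle e^{-\beta\sigma_{e'}}\rangle_H}.
\]
By \eqref{eq:leb} and Theorem \ref{thm:inputs}, this lies between $1$ and $1+C(\Kb^2+\ell^{-2}\Kb)(a-a')$ for $a\in e$, $a'\in e'$. For $e=e'$ the left side lies in $[1,e^\beta]$. Telescoping over the edges touching $A$ and those touching $J'$ gives \eqref{eq:attr}. By the GHS inequality, $0\le\langle\sigma_e\rangle_{H,\beta,h}-\langle\sigma_e\rangle_{H,\beta,0}\le M^2$. So each deleted edge adds between $0$ and $CM^2$ to $V$, while each deleted isolated vertex adds $2\log\cosh h$.
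\end{proof}

A \emph{cluster from $x$ to $y$} is a finite set $A\ni x,y$ with a pair of currents on $E(A)$, with sources $(\{x\}\triangle\{y\},\emptyset)$, whose open edges connect $A$. Let $w_{xy}(A)$ be the total weight of these pairs. For $\lambda\ge0$ set
\[
G^{J,\lambda}(x,y):=\sum_Aw_{xy}(A)R(A\mid J)e^{-\lambda|A|}.
\]
We omit $J$ if it is empty and $\lambda$ if it is zero. By switching, the truncated two-point function is the weight of the pairs of currents in which $x\not\leftrightarrow\fg$. Conditioning on the cluster of $x$ shows that $G^{\emptyset,0}(x,y)=G(y-x)$. Switching at $z$ gives
\begin{equation}\label{eq:onept}
\sum_{A\ni z}w_{xy}(A)R_S^0(A)=\tau_S(x,z)\tau_S(z,y),\qquad\sum_{A\ni z}w_{xy}(A)R(A\mid J)\le\Kb(x-z)\Kb(z-y),
\end{equation}
where the second bound holds because both backbones avoid $\fg$.

\begin{Lem}\label{lem:S}
For every finite $J$ and $\lambda\ge0$ there is a random set $\cS=\cS^{J,\lambda}$ such that $\E[R^0_\cS(A)]=R(A\mid J)e^{-\lambda|A|}$ for all finite $A$. Consequently,
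\[
G^{J,\lambda}(x,y)=\E[\tau_\cS(x,y)],\qquad-\partial_\lambda G^{J,\lambda}(x,y)=\sum_z\E[\tau_\cS(x,z)\tau_\cS(z,y)].
\]
\end{Lem}
\begin{proof}
Sample two sourceless currents on $\Lambda_n\setminus J$, and mark each vertex independently with probability $1-e^{-\lambda}$. Let $\cS$ consist of the vertices connected neither to $\fg$ nor to a mark. Given $\cS$, the currents on $\cS$ are sourceless and at zero field. Both sides of the identity therefore equal the probability that the vertices of $A$ are isolated and unmarked. By Lemma \ref{lem:interaction}, $S\mapsto R_S^0(A)$ is continuous in the product topology, so any weak limit as $n\to\infty$ works.
\end{proof}

\subsection{A decoupling inequality}

\begin{Lem}\label{lem:dec}
Let $T\ge1$ and $\theta\in(0,1]$. Let $p_i=(u_i,v_i)$, $1\le i\le k$, satisfy $|u_i-v_i|\le T\ell$. Let $d_{ij}$ be the distance between $\{u_i,v_i\}$ and $\{u_j,v_j\}$, and let $I_i:=C_T\sum_{j\ne i}(1\vee d_{ij})^{4-d}(1+d_{ij}/\ell)^{-d}$. Then
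\[
\E\Big[\prod_i\tau_\cS(p_i)\Big]\le\prod_i\Big(e^\theta G^{J,\lambda}(p_i)+(2\theta+\theta^{-2}I_i)\,G_c(u_i-v_i)\Big).
\]
\end{Lem}
\begin{proof}
Put $\pi_i(a):=G_c(u_i-a)G_c(a-v_i)/G_c(u_i-v_i)$, $f_i:=\psi*\pi_i\ge\pi_i$ and $F_i:=\sum_{j>i}f_j$. We write $f(B)=\sum_{b\in B}f(b)$. With $g(a)=[a]^{2-d}(1+|a|/\ell)^{2-d}$, one has $\pi_i\le C_T(g(\cdot-u_i)+g(\cdot-v_i))$. Splitting each convolution according to which argument is larger gives $(g*g*\psi)(a)\le C[a]^{4-d}(1+|a|/\ell)^{-d}$. Hence $\sum_a\pi_i(a)F_i(a)\le I_i$.

We claim that, for finite $B$,
\[
\tau_S(p_i)\le\sum_{A:\,F_i(A)\le\theta^2}w_{p_i}(A)R^0_{S\setminus B}(A)e^{-\Psi(A,B)}+\big(2f_i(B)+\theta^{-2}I_i\big)G_c(u_i-v_i).
\]
Indeed, $R^0_S(A)\le R^0_{S\setminus B}(A)$ if $A$ avoids $B$. By \eqref{eq:onept}, in units of $G_c(u_i-v_i)$, discarding the clusters that meet $B$ costs at most $\pi_i(B)$. Inserting the exponential then costs at most $f_i(B)$, and imposing $F_i(A)\le\theta^2$ costs at most $\theta^{-2}I_i$.

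Let $\Gamma_j$ be the $j$th factor in the statement and $\widetilde R(B):=\E[R_\cS^0(B)]$. We show by downward induction on $i$ that
\[
\E\Big[R^0_\cS(B)\prod_{j>i}\tau_\cS(p_j)\Big]\le\widetilde R(B)\,e^{F_i(B)/\theta}\prod_{j>i}\Gamma_j\qquad\text{for all finite }B.
\]
This is trivial for $i=k$. To pass from $i$ to $i-1$, insert the claim, use $R_S^0(B)R^0_{S\setminus B}(A)=R_S^0(A\cup B)$, and apply the hypothesis to $A\cup B$ and to $B$. It remains to note that $\widetilde R(A\cup B)e^{-\Psi(A,B)}\le\widetilde R(A)\widetilde R(B)$ by \eqref{eq:attr}, that $e^{F_i(A)/\theta}\le e^\theta$, and that $f_i(B)\le\theta e^{f_i(B)/\theta}$. The case $i=0$, $B=\emptyset$ is the lemma.
\end{proof}

\subsection{Volume and mixing}

\begin{Lem}\label{lem:volume}
For every finite $J$, one has $\sum_y\sum_Aw_{0y}(A)R(A\mid J)e^{c|A|/\ell^2}\le C\ell^2$.
\end{Lem}
\begin{proof}
Work in a finite box. Let $H_1,H_2$ be two subgraphs, and let $X\neq\emptyset$ contain an endpoint of every edge lying in only one of them. Let $\cC$ be the cluster of $X$ for sourceless currents on $H_1,H_2$, and put $\Phi_X(a):=\mathbf E[e^{a|\cC|}\mathbf 1_{\fg\notin\cC}]$.

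Suppose that $\Phi_X(a)\le e^{b|X|}$ for all such data, where $0\le b\le c\ell^{-2}$. Each $z\in\cC$ is joined by common open edges to some $v\in\cC$ within distance one of $X$. After switching, both currents have a backbone from $v$ to $z$ avoiding $\fg$. Reveal these backbones $\gamma_1,\gamma_2$ and the currents on their explored edges. What remains is a system of the same type, with $X$ enlarged by at most $C(1+|\gamma_1|+|\gamma_2|)$ vertices. By \eqref{eq:length},
\[
\Phi_X'(a)\le C|X|\,e^{b|X|}\|K^*\|_2^2\le C_1|X|\,e^{b|X|}.
\]
There are finitely many data and $\Phi_X(0)\le1$. By continuity, $\Phi_X(a)\le e^{2C_1a|X|}$ as long as $2C_1a\le c\ell^{-2}$. To conclude, reveal the backbone from $0$ to $y$, apply this bound, and use \eqref{eq:length} again.
\end{proof}

The next lemma transfers Theorem \ref{thm:mixing} to positive fields. Consider a sequence along which $(\beta,h)\to(\beta_c,0)$ and $n\to\infty$ with $n\le C\ell$. Fix $\lambda\ge0$. For \emph{zero-field} currents, let $\cC$ be the union of the clusters of the sources, and let $\Xi:=\exp(-V(\cC)-\lambda|\cC|/n^2)$.

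\begin{Lem}\label{lem:mixing}
Let $|x|,|y|\to\infty$. For fixed $v$, one has $\mathbf E^{0x,0y}[\Xi]-\mathbf E^{0x,vy}[\Xi]\to0$. For a fixed bounded local function $f$, and uniformly bounded functions $f'$ whose supports move away to infinity,
\[
\mathbf E^{0y,\emptyset}[ff'\Xi]=c(f)\,\mathbf E^{0y,\emptyset}[f'\Xi]+o(1),
\]
where $c(f)$ depends only on $f$.
\end{Lem}
\begin{proof}
Let $\cC_k$ be the set of vertices joined to the distant sources by open paths avoiding $\Lambda_k$. Condition on the currents on the edges touching $\cC_k$. The remaining currents live on a graph containing $\Lambda_k$, and their sources lie in $\Lambda_k$. Thus \eqref{eq:finite} gives
\begin{equation}\label{eq:dangling}
\mathbf E\big[|\cC\setminus\cC_k|\big]\le C_k.
\end{equation}
By \eqref{eq:V}, replacing $\cC$ by $\cC_k$ changes $\Xi$ by $o(1)$ in $L^1$. Theorem \ref{thm:mixing} now applies.
\end{proof}

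\section{The scaling limit}\label{sec:limit}

\begin{Prop}\label{prop:limit}
There exists $\kappa>0$ such that, with $L=\sqrt{\kappa\chi}$ and for every $T$,
\[
G(x)=(1+o(1))\,\kappa^{-1}L^{2-d}\,\mathbb G(x/L)
\]
as $(\beta,h)\to(\beta_c,0)$ and $|x|\to\infty$ with $|x|\le TL$.
\end{Prop}

\begin{proof}
Write $G^\lambda(x)=G^\lambda(0,x)$. For small $\lambda$,
\begin{equation}\label{eq:apriori}
0\le G_c(x)-G^\lambda(x)\le C(\lambda+\ell^{-2})[x]^{4-d},\qquad G^\lambda(x)\le C[x]^{2-d}e^{-c\sqrt\lambda|x|}.
\end{equation}
For the first bound, use \eqref{eq:leb} to compare $\beta$ with $\beta_c$, and then \eqref{eq:V} and \eqref{eq:onept}. For the second, use $d|A|\ge|\gamma|$, (B3) and Theorem \ref{thm:inputs}(i). Also $|\partial_\lambda G^\lambda(x)|\le C[x]^{4-d}$.

Consider any sequence $(\beta,h,n)$ with $n\to\infty$ and $n\le\ell$, where $(\beta_c,0)$ is allowed. Along a subsequence, the measures $n^{-2}\sum_xG^{\lambda/n^2}(x)\delta_{x/n}$ converge vaguely to densities $\cG^\lambda$ for all $\lambda\ge0$. By \eqref{eq:apriori} these are non-zero and at most $C|x|^{2-d}e^{-c\sqrt\lambda|x|}$.

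\medskip\noindent\emph{Step 1: a Riccati equation.} Let $\cS=\cS^{\emptyset,\lambda/n^2}$, let $f\ge0$ be continuous with compact support, and put $Y(v):=n^{-2}\sum_x\tau_\cS(v,x)f(x/n)$. These variables are bounded, and $\E[Y(v)]\to\int f\cG^\lambda$ for fixed $v$. Decomposing according to $\cC$ and using Lemma \ref{lem:S} gives
\[
\E[\tau_\cS(0,x)\tau_\cS(v,y)]=\tau_{\Z^d}(0,x)\,\tau_{\Z^d}(v,y)\,\mathbf E^{0x,vy}[\Xi].
\]
By monotonicity in each coordinate and telescoping, $\sum_{|y|\le Cn}|\tau_{\Z^d}(v,y)-\tau_{\Z^d}(0,y)|=O(n)$. Lemma \ref{lem:mixing} therefore yields $\E[Y(0)^2]=\E[Y(0)Y(v)]+o(1)$. By Lemma \ref{lem:dec},
\[
\limsup\E[Y(0)^2]\le\Big(e^\theta\!\int f\cG^\lambda+C_f\big(\theta+\theta^{-2}|v|^{4-d}\big)\Big)^2.
\]
Letting $v\to\infty$ and then $\theta\to0$ shows that the variance of $Y(0)$ vanishes. Hence $n^{-4}\sum_{x,y}\E[\tau_\cS(0,x)\tau_\cS(0,y)]\delta_{(x,y)/n}$ converges vaguely to $\cG^\lambda\otimes\cG^\lambda$. Insert this in Lemma \ref{lem:S}, using the translation invariance of $R$ and domination by $G_c\otimes G_c$. We obtain
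\[
\partial_\lambda\cG^\lambda=-\cG^\lambda*\cG^\lambda .
\]

\noindent\emph{Step 2: its solutions.} For each $k$, either $\widehat{\cG^\lambda}(k)=0$ for all $\lambda>0$, or $\widehat{\cG^\lambda}(k)=1/(\lambda+P(k))$ with $P(k)\ge0$. The second case holds on an open set containing $0$. The $j$th derivatives of $\widehat{\cG^\lambda}$ are $O(\lambda^{-1-j/2})$. So the third derivatives of $P=1/\widehat{\cG^\lambda}-\lambda$ are $O(\lambda^{-1/2})$ as $\lambda\to\infty$, and must vanish. Thus $P$ is quadratic on the component of $0$, which by continuity is all of $\mathbb R^d$. Lattice symmetry gives $P(k)=m+D\|k\|^2$, and $D>0$ by the Riemann--Lebesgue lemma. Therefore $\cG^0$ is the Green function of $m-D\Delta$.

\medskip\noindent\emph{Step 3: $D$ does not depend on the sequence.} The constant $D$ can be read from the singularity of $\cG^0$ at $0$. By \eqref{eq:apriori}, it suffices to consider critical sequences, for which $m=0$ by Theorem \ref{thm:inputs}(i). Suppose that the scales $n$ and $n'$ give $D$ and $D'$. After thinning one sequence we may assume $n\le n'$. Choose $\beta<\beta_c$ with $n'\sqrt{\beta_c-\beta}\to0$, and $h=0$. By \eqref{eq:apriori} the two limits are unchanged, so $n^{-2}\widehat G(k/n)\to1/(D\|k\|^2)$ as distributions.

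For small $\epsilon$, Theorem \ref{thm:inputs}(iv) gives
\[
\widehat G(\mathbf e_1/n)\le\widehat G\big((1-(d-1)\epsilon,\epsilon,\dots,\epsilon)/n\big)+C.
\]
With monotonicity in each coordinate, this places $\widehat G(\mathbf e_1/n)$, up to $O(1)$, between averages over two small boxes near $\mathbf e_1/n$. Hence $n^{-2}\widehat G(\mathbf e_1/n)\to1/D$, and likewise for $n'$. The monotonicity of $p_1^2\widehat G$ gives $D\le D'$. By symmetry $D=D'=:\kappa$.

\medskip\noindent\emph{Step 4: conclusion.} Lemma \ref{lem:MMS} upgrades vague convergence to locally uniform convergence away from $0$. For $n=\ell$, \eqref{eq:panis} gives $\chi/\ell^2\to1/m$, which proves the claim for $|x|\asymp\ell$. Critical sequences give $G_c(x)\sim\kappa^{-1}\mathcal F(0)\|x\|^{2-d}$, and then \eqref{eq:apriori} covers $|x|=o(\ell)$.
\end{proof}

\section{Decay in the random environment}\label{sec:quenched}

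From now on $L=\sqrt{\kappa\chi}\asymp\ell$, and ``$L$ large'' means that $(\beta,h)$ is close to $(\beta_c,0)$. Removing a set $J$ lowers the magnetisation and may slow down the decay. We will pay for this with the factor
\[
\pen(J):=\exp\big(|J|\,L^{-9/4}\big).
\]
Given $\delta>0$, use (B3) to choose $\beta'=\beta-c\delta L^{-2}$ such that $\rho_{\beta}(\gamma)e^{-\delta|\gamma|/(dL^2)}\le\rho_{\beta'}(\gamma)$ at zero field. Let $\tau'_S$ be $\tau_S$ at $\beta'$.

\begin{Prop}\label{prop:quenched}
Let $\varepsilon,\delta>0$. There exist $c,C>0$ such that, for $L$ large, each $S\subset\Z^d$ carries a function $\phi_S\ge0$ on $\Z^d$ with $\phi_S(0)=0$ and
\begin{align}
|\phi_S(x)-\phi_S(y)|&\le\|x-y\|/L+C,\label{eq:lip}\\
\tau'_S(x,y)&\le g(x-y)\,e^{-|\phi_S(x)-\phi_S(y)|},\qquad g(x):=C[x]^{2-d}e^{-c|x|/L}.\label{eq:line}
\end{align}
Moreover, for every finite $J$ and $\cS=\cS^{J,0}$,
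\begin{equation}\label{eq:fpp}
\E\Big[\sup_x e^{(1-\varepsilon)\|x\|/L-\phi_\cS(x)}\Big]\le C\pen(J).
\end{equation}
\end{Prop}

\begin{proof}
We may assume that $\varepsilon$ is small, and we prove \eqref{eq:fpp} with $4\varepsilon$ in place of $\varepsilon$.

\medskip\noindent\emph{Step 1: a local inequality.} Fix $x$ and let $f=\tau_S'(\cdot,x)$. By \eqref{eq:SL} and Theorem \ref{thm:inputs}(i), there is $b=C_\delta L\ge L$ such that
\begin{equation}\label{eq:half}
f(u)\le\tfrac12\max_{\|v-u\|\le b}f(v)\qquad\text{if }\|x-u\|>b.
\end{equation}
This remains true for smaller couplings. Let $T$ be large, $a\ge b$, $\|x-u\|>a+3b$ and $Z=\{v:a\le\|v-u\|\le a+3b\}$. Lower the couplings in $Z$ by $T^4L^{-2}$, and call the resulting function $\tilde f\le f$. Iterating \eqref{eq:half} bounds $\tilde f(u)$ by its maximum over the middle third of $Z$. From there we can apply \eqref{eq:SL} $\lfloor cT^2\rfloor$ times inside $Z$, with sets of diameter $CL/T^2$. Bounding $f-\tilde f$ by \eqref{eq:leb}, we get
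\begin{equation}\label{eq:soft}
f(u)\le2e^{-cT^2}\max_Zf+CT^4L^{-2}\sum_{v\in Z}\tau_S'(u,v)f(v).
\end{equation}

Partition $\Z^d$ into cubes $Q$ of side $\lfloor L\rfloor$. Let $Y_Q:=L^{-d-2}\sum\tau_S(u',v)$, the sum being over $u'$ within distance $4b$ of $Q$ and $v$ with $|\|v-u'\|-TL|\le7b$. Use \eqref{eq:soft} with $a=TL$, and bound $\tau'_S(u,v)$ there by \eqref{eq:soft} with $a=b$. With $T':=T+3b/L$, this gives
\[
f(u)\le T^C\big(e^{-cT^2}+Y_Q\big)\max_{\|v-u\|\le T'L}f(v)\qquad\text{if }u\in Q,\ \|x-u\|>T'L.
\]
Call $Q$ and its points \emph{good} if $Y_Q\le e^{-(1-\varepsilon/2)T}$, and \emph{bad} otherwise. For $T$ large, the prefactor at a good point is at most $e^{-(1-\varepsilon)T'}$.

\medskip\noindent\emph{Step 2: definition of $\phi_S$.} Consider sequences $0=u_0,\dots,u_n=x$ with steps of length at most $T'L$. Let $\phi_S(x)$ be $(1-2\varepsilon)T'$ times the least possible number of good points among $u_0,\dots,u_{n-1}$. Then \eqref{eq:lip} is clear. If $\|x-y\|>2T'L$, iterate Step 1 from $y$, using \eqref{eq:half} at bad points, until the distance to $x$ is at most $2T'L$. By symmetry in $x$ and $y$,
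\[
\tau_S'(x,y)\le CL^{2-d}e^{-|\phi_S(x)-\phi_S(y)|/(1-\varepsilon)}.
\]
A geometric mean with Theorem \ref{thm:inputs}(i) gives \eqref{eq:line}. For closer points, \eqref{eq:line} follows from \eqref{eq:lip}.

\medskip\noindent\emph{Step 3: bad cubes are rare.} Call $Q$ \emph{dense} if $\sum_{z\in J}e^{-c\operatorname{dist}(z,Q)/L}>L^{5/2}$, with $c$ small. At most $C|J|L^{-5/2}$ cubes are dense. By \eqref{eq:attr} and \eqref{eq:onept},
\[
G^J(u,v)\le G(u-v)+\sum_{z\in J}\sum_a\Kb(u-a)\Kb(a-v)\psi(a-z).
\]
If $Q$ is not dense, the last term contributes $O(L^{2-d+5/2})=o(1)$ to $\E[Y_Q]$. Hence $\E[Y_Q]\le T^Ce^{-T}$ by Proposition \ref{prop:limit}.

Fix an integer $p$, and take $k$ non-dense cubes at mutual distances at least $10dT'L$. Expand $\prod_QY_Q^p$ and apply Lemma \ref{lem:dec} with $\theta=e^{-T}$. Pairs from other cubes contribute $O(L^{4-d})$ to $I_i$, uniformly in $k$. Pairs from the same cube contribute a bounded amount, which tends to $0$ outside a vanishing proportion of the $p$-tuples. Thus $\E[\prod_QY_Q^p]\le(T^Ce^{-T})^{pk}$ for $L$ large. If $T$ was fixed large enough, these cubes are all bad with probability at most $e^{-pk}$. By extracting separated subfamilies, we conclude that for any $\epsilon_0>0$ and $L$ large, any $k$ non-dense cubes are all bad with probability at most $\epsilon_0^k$.

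A shortest minimising sequence for $\phi_\cS(x)$ visits each cube at most twice. Say it has $n\ge\|x\|/(T'L)$ steps, $k$ of which start in bad non-dense cubes. Then
\[
(1-4\varepsilon)\|x\|/L-\phi_\cS(x)\le T'(k-2\varepsilon n)+C_T|J|L^{-5/2}.
\]
There are at most $C_T^n$ possible sequences of cubes. The probability that one of them has $k\ge\varepsilon n$ is at most $(2C_T)^n\epsilon_0^{\varepsilon n/2}$. Take $\epsilon_0$ small and sum over $n$.
\end{proof}

\begin{Coro}\label{cor:run}
For every $\varepsilon>0$, $L$ large and $J$ finite,
\[
\sum_y\sum_Aw_{0y}(A)R(A\mid J)\,\pen(A)^{20}e^{(1-\varepsilon)\|y\|/L}\le C_\varepsilon L^2\pen(J).
\]
\end{Coro}
\begin{proof}
We have $\sum_Aw_{0y}(A)R^0_S(A)e^{-\delta|A|/L^2}\le\tau'_S(0,y)$. So Proposition \ref{prop:quenched} gives the bound with $e^{-\delta|A|/L^2}$ in place of $\pen(A)^{20}$, for all $\varepsilon,\delta>0$. Combine this with Lemma \ref{lem:volume} by H\"older's inequality, taking $\delta$ small in terms of $\varepsilon$.
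\end{proof}

\section{Gates and blocks}\label{sec:blocks}

Set $q:=q_0L^{-2}$. The large constants $q_0$, $r_0$ and $r\ge r_0$ will be fixed in this order. Constants may depend on $q_0$ and $r_0$, but not on $r$ unless indicated.

\subsection{Cutting a cluster}

A \emph{state} is a tuple $s=(N,U,D,B_1,B_2)$. Here $0\in N\subset\Lambda_{r_0}$ is connected, $N\subset U\subset\Lambda_r$, and $D$ is a set of neighbours of $N$ outside $\Lambda_{r_0}$. The sets $B_1,B_2\subset D$ have odd and even cardinality respectively. We call $U$ the \emph{memory}. We add the initial state $s_0=(\emptyset,\emptyset,\{0\},\{0\},\emptyset)$ and a terminal state $\dagger$. There are finitely many states.

A \emph{cluster from $s$ to $x$} is a finite set $A\supset D\cup\{x\}$ with a pair of currents on $E(A)$, with sources $(B_1\triangle\{x\},B_2)$, such that every vertex is connected to $D$. For $z\in A$, let $N_z$ and $U_z$ be the open clusters of $z$ within $z+\Lambda_{r_0}$ and $z+\Lambda_r$. Let $F_z$ be the set of vertices joined to $D$ by an open path avoiding $N_z$. We call $z$ a \emph{gate} if
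\[
N_z\cap D=\emptyset\qquad\text{and}\qquad x\notin F_z\cup N_z.
\]

Cutting at a gate produces a head and a tail. The \emph{head} is $F_z\cup N_z$ with its currents, together with the \emph{exit currents} on the edges from $N_z$ to the rest of $A$. Open exit edges leave $z+\Lambda_{r_0}$. Let $D'$ be the set of their outer endpoints, and $B_i'$ the set of those receiving an odd total $\n_i$. The \emph{final state} $s'$ is $(N_z,U_z,D',B_1',B_2')$ translated by $-z$. Up to this translation, the \emph{tail} $A\setminus(F_z\cup N_z)$ is a cluster from $s'$.

We also need heads on their own. A \emph{head from $s$ to $z$} is a finite $A\supset D\cup\{z\}$, with currents on $E(A)$ and separate exit currents on the edges from $N_z$ to the outside of $z+\Lambda_{r_0}$. We require that $N_z\cap D=\emptyset$, that $A=F_z\cup N_z$, and that the sources are $(B_1,B_2)$ when exit edges are counted only at their inner endpoint. We do not require $D'\cap A=\emptyset$. Cutting is then a weight-preserving bijection between clusters with a chosen gate and pairs of a head and a compatible tail with disjoint vertex sets.

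For gates, write $z\prec z'$ if $F_{z'}$ contains $N_z$ and all its neighbours along open edges.

\begin{Lem}\label{lem:order}
The relation $\prec$ is a strict partial order, and gates with $|z-z'|>2r_0+1$ are comparable. The gates of the tail at $z$ are the gates $z'\succ z$, in the same order. The gates $z'\prec z$ are determined by the head.
\end{Lem}
\begin{proof}
Fix an open path from $D$ to $x$. It meets both $N_z$ and $N_{z'}$. If $|z-z'|>2r_0+1$ and it meets $N_z$ first, then $z\prec z'$, because $N_z$ is connected.

Suppose $z\prec z'$. The last visit of the path to $N_z\cup N_{z'}$ is in $N_{z'}$, as otherwise $x\in F_{z'}$. So $N_{z'}$ is joined to $x$ avoiding $N_z$, and is therefore disjoint from $F_z$. Thus $N_{z'}$ lies in the tail, it avoids $D'$, and $F_z\cup N_z\subset F_{z'}$. This gives transitivity, and shows that $z'$ is a gate of the tail. Conversely, a gate $z'$ of the tail has the same set $N_{z'}$ in $A$, and its set $F_{z'}$ in $A$ is obtained by adding $F_z\cup N_z$.

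Finally, a subset of $F_z$ separates $D$ from $x$ if and only if it separates $D$ from $N_z$ in the head.
\end{proof}

To select gates, let $\cZ$ follow a translation-invariant Gibbs measure of the hard-core gas on $\Z^d$ with fugacity $q$, whose points are more than $2r_0+1$ apart. For finite $X\not\ni z$, the Gibbs property gives
\begin{equation}\label{eq:hc}
q-Cq^2\le\mathbb P[z\in\cZ\mid\cZ\cap X=\emptyset]\le q,\qquad\mathbb P[\cZ\cap X=\emptyset]\le e^{-q|X|/2}.
\end{equation}
We cut at the first gate lying in $\cZ$, and repeat in the tail with an independent copy of $\cZ$. This leads to two kinds of \emph{blocks} $\omega$, with weights $\mathsf w(\omega)$.
\begin{itemize}
\item A head from $s$ to $z$. Its current weight is multiplied by $\mathbb P[z\in\cZ,\ \cZ\cap X=\emptyset]$, where $X$ is the set of gates preceding $z$.
\item A cluster from $s$ to $x$, with final state $\dagger$. Its current weight is multiplied by $q\,\mathbb P[\cZ\cap X=\emptyset]$, where $X$ is the set of its gates.
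\end{itemize}
No block starts from $\dagger$. A \emph{run} $\bo=(\omega_1,\dots,\omega_k)$ is a sequence of translated blocks, each starting at the endpoint and in the final state of the previous one. Let $A_i$ and $y_i$ be their vertex sets and endpoints, and put $A(\bo)=\bigcup A_i$ and $y=y_k$. Define
\[
W(\bo\mid J):=\prod_{i=1}^k\mathsf w(\omega_i)\,R(A_i\mid J\cup A_1\cup\dots\cup A_{i-1}).
\]
Let $\mathbf H(s,s';y)$ be the sum of $W(\bo\mid U)$ over the non-empty runs from $s$ that end at $y$ in state $s'$, where $U$ is the memory of $s$. By Lemma \ref{lem:order},
\begin{equation}\label{eq:HG}
\mathbf H(s_0,\dagger;x)=q\,G(x).
\end{equation}

\subsection{Comparison with ordinary clusters}\label{sec:closing}

Three operations turn a run into a cluster from $0$ to $y$.

\emph{Gluing.} A run of non-zero weight glues to a head or to a cluster from $s$. Fix the result, and sum the product of the selection factors over all ways of cutting it into blocks. For a cluster the sum is $q$. For a head it lies in $[q-Cq^2,q]$. Indeed, it would equal $1$ if the requirement $y\in\cZ$ were dropped from the last factor, and \eqref{eq:hc} applies. Decompositions that also cut at a given earlier point contribute at most $q^2$.

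\emph{Closing the start.} If $s\ne s_0$, put a fixed pair of currents on $E(N)$ and on the edges from $N$ to $D$, with all these edges open and with sources $(B_1\triangle\{0\},B_2)$. If $J\supset N$, then $R(A\mid J)\le CR(A\cup N\mid J\setminus N)$.

\emph{Closing the end.} For a head, erase the exit currents. Keep all open edges of $E(N_y)$ open and all closed ones closed, and change the currents on them so that the sources become $(\{0,y\},\emptyset)$. These open edges connect $N_y$. Hence, for any sources of the right parity, the total weight of the currents on them lies between two positive constants.

Consequently, let $J\supset N$ and let $f\ge0$ depend on $y$ and on the open edges after closing. Then
\begin{equation}\label{eq:compare}
\sum_{\bo}W(\bo\mid J)f\le CL^{-2}\sum_y\ \sum_{\text{clusters from $0$ to $y$}}(\text{current weight})\,R(A\mid J\setminus N)\,f .
\end{equation}
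If the left side is restricted to single blocks, we may insert $e^{-q|X|/2}$ on the right. In particular, the runs ending at $y$ have weight at most $CL^{-2}\Kb(y)$. Those that also contain $a$ have weight at most $CL^{-2}\Kb(a)\Kb(y-a)$.

\subsection{Decay of a single block}

\begin{Prop}\label{prop:block}
One can choose $q_0$ and $r_0$ such that, for $L$ large, every state $s$ and every finite $J\supset N$,
\[
\sum_{\text{blocks }\omega}W(\omega\mid J)\,e^{\frac98\|y\|/L}\le C\pen(J).
\]
\end{Prop}

\begin{proof}
\emph{Step 1: reduction.} Close the block and let $\gamma$ be the backbone of $\n_1$ from $0$ to $y$. Delete the edges of $\overline\gamma$ and consider the open components of $A$ that remain. The \emph{span} of a component is the smallest time interval containing all $t$ such that $\gamma_t$ is within distance one of it. A time is \emph{covered} if it lies in a span of length at least $r_0$. Let $\mathsf u$ be the number of uncovered times.

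Let $z=\gamma_t$ be farther than $2r_0+2$ from $0$ and $y$. Then $N_z$ contains $\gamma_{t'}$ whenever $|t'-t|\le r_0$. Suppose an open path joins $0$ to $y$ avoiding $N_z$. Some piece of it, possibly trivial, goes from a vertex visited before time $t-r_0$ to one visited after time $t+r_0$, and has no interior vertex on $\gamma$. Then $t$ is covered. So if $t$ is uncovered, $N_z$ separates $0$ from $y$ and $z\in X$. Hence $|X|\ge\mathsf u/(d+1)-C$.

Put $q'=q/(2d+2)$. Take $\phi=\phi_S$ from Proposition \ref{prop:quenched}, with $\varepsilon=1/25$ and with a small $\delta$ depending only on $d$. We claim that, for all $S$ and zero-field currents on $S$,
\begin{equation}\label{eq:claim}
\sum_y\tau_S(0,y)\,\mathbf E_S^{0y,\emptyset}\big[e^{-q'\mathsf u-\delta|A|/L^2}\big]\,e^{\frac54\phi(y)}\le CL^2.
\end{equation}
Given this, Lemma \ref{lem:S}, \eqref{eq:fpp} and \eqref{eq:compare} yield $\sum_\omega W(\omega\mid J)e^{\frac65\|y\|/L-\delta|A|/L^2}\le C\pen(J)$. H\"older's inequality with weights $\frac{15}{16},\frac1{16}$ and Lemma \ref{lem:volume} then prove the proposition. In the proof of \eqref{eq:claim}, constants do not depend on $r_0$.

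\medskip\noindent\emph{Step 2: selecting disjoint stretches.} Mark each time $0<t<|\gamma|$ independently with probability $1-e^{-q'}$. Then $e^{-q'\mathsf u}$ is at most the probability that all marks are covered. A piece of $\gamma$ required to have no interior mark is called \emph{heavy}. By (B3), Theorem \ref{thm:inputs}(i) and \eqref{eq:lip}, we can fix $q_0$ so that heavy pieces from a given point have total weight at most $CL^2$, even with a factor $e^{\frac32|\Delta\phi|}$. Here $\Delta\phi$ is the increment of $\phi$ along the piece. This settles the case without marks.

For each mark choose a span $[t_1,t_2]$ covering it. Extend it to a \emph{stretch} $[t^-,t^+]$, where $t^-$ is the last mark before $t_1$, or $0$, and $t^+$ is the first mark after $t_2$, or $|\gamma|$. The \emph{range} of the stretch is the smallest interval containing the values of $\phi(\gamma_t)$ at $t^\pm,t_1,t_2$ and at its marks, enlarged on each side by a large constant $C_1$.

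The ranges cover $[0,\phi(y)]$. So some pairwise disjoint ones have total length at least $\phi(y)/2$. The corresponding stretches are disjoint in time, since stretches that meet share a mark or an endpoint of $\gamma$. Their components are distinct.

Each selected stretch consists of a heavy piece, a \emph{loop} $\gamma[t_1,t_2]$, and another heavy piece. Split the loop at the mark that maximises the sum of the two values of $|\Delta\phi|$. The length of the range is then at most $2C_1$ plus the sum of $|\Delta\phi|$ over these four pieces. Call the pieces of $\gamma$ outside the selected stretches \emph{connectors}. With $k$ stretches, we get
\begin{equation}\label{eq:budget}
\tfrac54\phi(y)\le C_1k+\sum_{\text{connectors}}|\Delta\phi|+\sum_{\text{loops}}|\Delta\phi|+\tfrac12\sum_{\text{half-loops}}|\Delta\phi|+\tfrac32\sum_{\text{heavy}}|\Delta\phi|.
\end{equation}

\noindent\emph{Step 3: the cost of the loops.} The $j$th component contains vertices $a_j,a_j'$ within distance one of the two ends of its loop. Condition on $\gamma$, and switch the pairs $\{a_j,a_j'\}$ along edges off $\overline\gamma$. As the components are distinct, $\n_1$ now has disjoint backbones from $a_j$ to $a_j'$. Together with $\gamma$ they use at most $d|A|$ edges. So the factor $e^{-\delta|A|/L^2}$ lets us evaluate all backbones at $\beta'$. By \eqref{eq:line}, the $j$th new backbone contributes at most $Cg(a_j-a_j')e^{-|\Delta\phi|}$, which pays for the loop terms in \eqref{eq:budget}.

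The current $\n_2$ contributes $\langle\prod_j\sigma_{a_j}\sigma_{a'_j}\rangle_S$. Number the stretches in the order of their ranges. If $C_1$ is large, \eqref{eq:lip} shows that the $i$th and $j$th pairs are at least $|i-j|L$ apart. The Gaussian inequality then bounds this contribution by
\[
\prod_j\big(G_c(a_j-a_j')+CL^{2-d}\big).
\]

We now sum over the pieces of $\gamma$, from last to first, using (B1), (B2) and \eqref{eq:line}. A connector or a heavy piece costs $CL^2$. A loop with its splitting mark costs at most
\[
Cq\sum_{u,u'}g(u)g(u')g(u+u')\big(G_c(u+u')+L^{2-d}\big).
\]
The term with $L^{2-d}$ is $O(qL^{4-d})$. The other sum is dominated by the convergent series $C\sum G_c(u)G_c(u')G_c(u+u')^2$. We have not yet used that one half-loop has at least $r_0/2$ steps, and so reaches distance $cr_0^{1/d}$. Cutting it there shows that the contribution of any fixed $(u,u')$ tends to $0$ as $r_0\to\infty$. Hence a loop costs at most $\epsilon q$, where $\epsilon$ is arbitrarily small if $r_0$ and $L$ are large.

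The marks at $t^\pm$ cost $q$ each. If $t^-=0$ or $t^+=|\gamma|$, that mark is absent, and so is the adjacent connector. The sum over all $k$ is therefore at most $CL^2\sum_k(C\epsilon)^k$. Fixing $r_0$ large proves \eqref{eq:claim}.
\end{proof}

Let $\rad(\omega)$ be the largest distance from the starting point of $\omega$ to one of its vertices. The one-point bound after \eqref{eq:compare} gives $\sum_\omega W(\omega\mid J)e^{c\rad(\omega)/L}\le CL^2$. Combine this with Proposition \ref{prop:block} and Lemma \ref{lem:volume} by H\"older's inequality. With $\theta:=1/50$, for small $a\ge0$ and functions $0\le f_1,f_2\le1$ of the block, we obtain
\begin{equation}\label{eq:holder}
\sum_\omega W(\omega\mid J)\,e^{((1+\theta)\|y\|+a\rad(\omega))/L}\,\pen(A)^{20}f_1f_2\le CL^{Ca}\pen(J)\prod_{i=1,2}\Big(\sum_\omega W(\omega\mid J)f_i\Big)^\theta.
\end{equation}

\section{The renewal equation}\label{sec:renewal}

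\subsection{The expansion}

Let $\bo$ be a run of $k$ blocks from a state with memory $U\subset J$. Let $\bo^-$ consist of its first $k-1$ blocks, and let $A^-=A(\bo^-)$. Set
\[
W^*(\bo\mid J):=W(\bo^-\mid J)\big(W(\omega_k\mid J\cup A^-)-W(\omega_k\mid U\cup A^-)\big).
\]
With the empty run having weight $1$, telescoping gives
\begin{equation}\label{eq:telescope}
W(\bo\mid J)=W(\bo\mid U)+\sum_{j=1}^kW^*(\bo_{\le j}\mid J)\,W\big(\bo_{>j}\mid U\cup A(\bo_{\le j})\big).
\end{equation}
Start from $W(\bo\mid U)=W(\omega_1\mid U)W(\bo_{>1}\mid U\cup A_1)$, and apply \eqref{eq:telescope} repeatedly to the last factor. This yields
\begin{equation}\label{eq:pathwise}
W(\bo\mid U)=\sum_{j=1}^k\Pi(\bo_{\le j})\,W(\bo_{>j}\mid U_{y_j}),
\end{equation}
where $U_{y_j}$ is the memory after the $j$th block and
\[
\Pi(\bo):=\sum_{m\ge0}\ \sum_{\bo=\bo^0\cdots\bo^m}W(\bo^0\mid U^0)\prod_{i=1}^mW^*\big(\bo^i\mid U^{i-1}\cup A(\bo^{i-1})\big).
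\]
The inner sum is over the ways of cutting $\bo$ into non-empty runs, with $\bo^0$ a single block, and $U^i$ is the memory at the start of $\bo^i$. Let $\mathbf Q(s,s';y)$ be the sum of $\Pi$ over the runs from $s$ that end at $y$ in state $s'$.

\begin{Prop}\label{prop:conv}
There exist $\alpha>0$ and $r$ such that, for $L$ large, the series defining $\mathbf Q$ converges absolutely and $\sum_y|\mathbf Q(s,s';y)|e^{(1+\alpha)\mathbf u\cdot y/L}\le C$ for every unit vector $\mathbf u$. In particular, by \eqref{eq:pathwise},
\begin{equation}\label{eq:renewal}
\mathbf H=\mathbf Q+\mathbf Q*\mathbf H.
\end{equation}
\end{Prop}

\begin{proof}
Write $\bar v:=\mathbf u\cdot v/L$ and $\eta:=\theta^2/20$. For a state $s\ne s_0,\dagger$ and $J\supset U$, define
\[
\mathsf n(J):=1\wedge\sum_{b\in J\setminus U}[b]^{2-d},\qquad\mathsf o(J):=\max_{b\in J}\bar b,\qquad\mathcal W(J):=\pen(J)^7\big(\mathsf n(J)^\theta+L^{-\eta}e^{2\alpha\mathsf o(J)}\big).
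\]
For a run $\bo$, let $J':=(U\cup A(\bo))-y$, considered with the final state of $\bo$. Put $\mathcal W(J')=0$ if that state is $\dagger$. We claim that
\begin{equation}\label{eq:lyap}
\sum_{\bo}|W^*(\bo\mid J)|e^{(1+\alpha)\bar y}\,\mathcal W(J')\le\tfrac12\mathcal W(J),\qquad\sum_{\bo}|W^*(\bo\mid J)|e^{(1+\alpha)\bar y}\le C\mathcal W(J).
\end{equation}
Choose $\alpha\le\theta$ so small that all factors $L^{C\alpha}$ below are at most $L^{\eta/2}$. By \eqref{eq:holder}, the first block satisfies $\sum_\omega W(\omega\mid U)e^{(1+\alpha)\bar y}(1+\mathcal W(J'))\le C$. So \eqref{eq:lyap} bounds the $m$th term of the series by $C2^{-m}$, and the proposition follows.

We prove the first inequality in \eqref{eq:lyap}; omitting $\mathcal W(J')$ from the argument gives the second. By \eqref{eq:attr},
\[
|W^*(\bo\mid J)|\le W(\bo^-\mid J)\big(W(\omega_k\mid J\cup A^-)+W(\omega_k\mid U\cup A^-)\big)f,\qquad f:=1\wedge\Psi(A_k,J\setminus U).
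\]
For blocks starting at $v$, and any removed set as in \eqref{eq:compare}, the one-point bound gives
\begin{equation}\label{eq:hit}
\sum_\omega W(\omega\mid\cdot)\,\Psi(A,\{b\})\le C(\Kb*\psi)(b-v)\le C[b-v]^{2-d}.
\end{equation}

\noindent\emph{Runs of one block.} We first show that $\mathsf n(J')$ is small on average. Suppose that $y+b\in A\setminus U_y$ and $|y|>3r$. Close the block and switch at $y+b$. The backbone from $y+b$ to $y$ must then leave $y+\Lambda_r$. The blocks with $|y|\le3r$ and the points of $U$ contribute $O_r(L^{-2})$. Therefore
\[
\sum_\omega W(\omega\mid\cdot)\,\mathsf n(J')\le C\sum_b[b]^{2-d}\Big(G_c(b)\wedge\sum_{|a|>r}G_c(a)G_c(a-b)\Big)+C_rL^{-2}=:\epsilon .
\]
By dominated convergence, $\epsilon$ is arbitrarily small if $r$ and then $L$ are large. Also $\mathsf o(J')\le2\rad(\omega)/L+1$. By \eqref{eq:holder} and \eqref{eq:hit}, the contribution of these runs is at most
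\[
C\pen(J)\,\mathsf n(J)^\theta\big(\epsilon^{\theta^2}+L^{-\eta/2}\big)\le\tfrac14\mathcal W(J).
\]

\noindent\emph{Runs of $k\ge2$ blocks.} We have $\operatorname{dist}(A_k,J)/L\ge\bar y-2\rad(\omega_k)/L-\mathsf o(J)$ and $\psi(x)\le Ce^{-c\|x\|/L}$. From $f\le f^{1/2}\Psi(A_k,J)^{2\alpha/c}$ we get
\[
f\,e^{(1+\alpha)\bar y}\le CL^{C\alpha}\,\pen(J)\pen(A_k)\,e^{2\alpha\mathsf o(J)+4\alpha\rad(\omega_k)/L}\,f^{1/2}e^{(1-\alpha)\bar y}.
\]
Thus the interaction brings the tilt below the mass. Furthermore, with $y_0=0$,
\[
\mathcal W(J')\le C\pen(A(\bo))^7\sum_{j=1}^k\exp\big(2\alpha(\bar y_{j-1}-\bar y+\rad(\omega_j)/L)\big).
\]
For each $j$, split $\bo$ into at most five parts: the blocks $\omega_j,\omega_{k-1},\omega_k$, and the runs before and after $\omega_j$. A part with displacement $v$ carries a tilt at most $e^{(1-\alpha)\|v\|/L}$. Sum over the parts from last to first, using \eqref{eq:holder} for the blocks, and \eqref{eq:compare} with Corollary \ref{cor:run} for the runs. Each sum produces one factor $\pen$ of $J$ and of the earlier parts. The latter are absorbed by the factors $\pen(A)^{20}$.

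It remains to extract a gain from $f^{1/2}$. By \eqref{eq:hit}, the sum over $\omega_k$ leaves the factor $(1\wedge\sum_{b\in J}[b-y_{k-1}]^{2-d})^{\theta/2}$. Next,
\[
\sum_{\omega_{k-1}}W(\omega_{k-1}\mid\cdot)\sum_{b\in J}[b-y_{k-1}]^{2-d}\le CL^{-2}\sum_{b\in J}[b-y_{k-2}]^{4-d}\le CL^{-2}|J|^{4/d}\le CL^{-1/5}\pen(J).
\]
By \eqref{eq:holder}, the sum over $\omega_{k-1}$ therefore gains a factor $CL^{-\theta^2/10}\pen(J)$. These runs contribute at most
\[
C_\alpha L^{C\alpha-2\eta}\,\pen(J)^7e^{2\alpha\mathsf o(J)}\le\tfrac14\mathcal W(J).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:pole}}

The parameters $\alpha$ and $r$ are now fixed.

\begin{Lem}\label{lem:rank}
There exist non-negative vectors $a,a'$, indexed by the states, such that for $|y|\asymp L$,
\[
\mathbf H(s,s';y)=q\,G(y)\,\big(a(s)a'(s')+o(1)\big).
\]
\end{Lem}
\begin{proof}
We keep track of the weights in Section \ref{sec:closing}. If $s=\dagger$ or $D\cap U\ne\emptyset$, take $a(s)=0$. Gluing gives the factor $q(1+o(1))$. The final state of the run is that of the glued head, unless there is an earlier cut within distance $2r+1$ of $y$. Such cuts contribute $O(q^2)$.

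After closing the start, the constraints at $0$ say that the currents take prescribed values on all edges touching $U$. This is a local event depending only on $s$. Weights are divided by $R(U)$ and by the weight of the added currents, and both converge. By \eqref{eq:V}, the isolated vertices of $U$ change $V$ by $o(1)$.

Closing the end multiplies weights by a ratio of total weights of currents on $E(N_y)$ and on the exit edges. We include in it the indicator that $N_y$ and $U_y$ are as prescribed by $s'$. The result is a bounded local function near $y$, which depends only on $s'$ and converges uniformly as $\beta\to\beta_c$.

One constraint remains: all vertices of $A\setminus N_y$ are joined to $0$ avoiding $N_y$. By \eqref{eq:dangling}, applied at $y$, the vertices failing this are bounded in number in expectation. So we may replace ``joined to $0$'' by ``joined to the outside of $y+\Lambda_k$'', imposed on the open neighbours of $N_y$. This event is local, and the error vanishes as $k\to\infty$, uniformly in $L$. If $s'=\dagger$, there is no condition at $y$.

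Up to an arbitrarily small multiple of $qL^{2-d}$, we have thus written $\mathbf H(s,s';y)$ as
\[
q\,\tau_{\Z^d}(0,y)\,\mathbf E^{0y,\emptyset}\big[f_s\,f'_{s'}\,e^{-V(\cC)}\big],
\]
where $f_s$ and $f'_{s'}$ are bounded, non-negative, and local near $0$ and $y$ respectively. Apply Lemma \ref{lem:mixing} at $0$ and then at $y$. Since $\tau_{\Z^d}(0,y)\mathbf E^{0y,\emptyset}[e^{-V(\cC)}]=G(y)\asymp L^{2-d}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pole}]
Let $\widetilde{\mathbf H}(\zeta)=\sum_y\mathbf H(\cdot,\cdot;y)e^{\zeta\cdot y/L}$, and define $\widetilde{\mathbf Q}$ likewise. By Proposition \ref{prop:conv}, $\widetilde{\mathbf Q}$ is holomorphic and uniformly bounded on the tube. On $i\mathbb R^d$, \eqref{eq:renewal} reads $(I-\widetilde{\mathbf Q})(I+\widetilde{\mathbf H})=I$. There, by Lemma \ref{lem:rank}, Proposition \ref{prop:limit} and the bound $\mathbf H\le CL^{-2}\Kb$,
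\[
\widetilde{\mathbf H}(\zeta)\longrightarrow\frac{q_0}{\kappa}\,\frac{a\otimes a'}{1-\zeta\cdot\zeta}.
\]
Put $c_*=(q_0/\kappa)\,a\cdot a'$ and define
\[
\mathcal D:=(1+c_*-\zeta\cdot\zeta)\det(I-\widetilde{\mathbf Q}),\qquad\mathcal N:=\frac{\kappa}{q_0}(1+c_*-\zeta\cdot\zeta)\operatorname{adj}(I-\widetilde{\mathbf Q})(s_0,\dagger).
\]
These functions are holomorphic and locally uniformly bounded on the tube. By \eqref{eq:HG}, $\mathcal N/\mathcal D=\chi^{-1}\sum_xG(x)e^{\zeta\cdot x/L}$ on $i\mathbb R^d$. Since the limit of $\widetilde{\mathbf H}$ has rank one, $\mathcal D\to1-\zeta\cdot\zeta$ on $i\mathbb R^d$, and hence $\mathcal N\to1$ there. By Vitali's theorem, both limits hold locally uniformly on the tube. Thus $\mathcal D/\mathcal N$ is the required extension of $\Gamma$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:oz}

For $L$ large, Theorem \ref{thm:pole} shows that $\mathcal O:=\{\mu\in\mathbb R^d:\|\mu\|<1+\alpha/2,\ \Gamma(\mu)>0\}$ is a smooth strictly convex domain close to the unit ball. The Laplace transform of a positive measure is singular at its abscissa of convergence. Applying this along rays shows that $\sum_xG(x)e^{\mu\cdot x/L}$ converges for $\mu\in\mathcal O$.

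Given $x\ne0$, let $X=x/L$ and let $\mu\in\partial\mathcal O$ maximise $\mu\cdot X$. Then $v:=-\nabla\Gamma(\mu)$ is a positive multiple of $X$. Uniformly in $x$, we have $\mu=x/\|x\|+o(1)$ and $\|v\|\to2$. We claim that, as $L\to\infty$ and $\|X\|\to\infty$,
\begin{equation}\label{eq:far}
G(x)=(1+o(1))\,\frac{L^{2-d}}{2\kappa}\,(2\pi\|X\|)^{-(d-1)/2}e^{-\mu\cdot X}.
\end{equation}

We use the smoothing method for local limit theorems \cite[Chapter~10]{Bre}. Let $f(Y)=(2\pi)^{-d}\int\hat f(k)e^{ik\cdot Y}\mathrm dk$ be non-negative, with $\hat f$ smooth and compactly supported. Write
\[
\Gamma(\mu+ik)=-iv\cdot k+\Theta(k).
\]
The function $\Theta$ and its gradient vanish at $0$. By Theorem \ref{thm:pole}, $\Theta\to\|k\|^2$ with all derivatives on compact sets. In particular, $\mathrm{Re}\,\Theta\ge\|k\|^2/2$ on the support of $\hat f$. Fourier inversion gives
\[
\frac1\chi\sum_yG(y)e^{\mu\cdot y/L}f\Big(\frac{y-x}L\Big)=\int\frac{\hat f(k)e^{-ik\cdot X}}{\Gamma(\mu+ik)}\frac{\mathrm dk}{(2\pi)^d}=\int_0^\infty p_t\,\mathrm dt,
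\]
where $p_t:=(2\pi)^{-d}\int\hat f(k)e^{-t\Theta(k)-ik\cdot(X-tv)}\mathrm dk$. To justify the first equality, replace $\mu$ by $u\mu$ and let $u\uparrow1$. The left side converges by positivity, and the integrand on the right is dominated by $C\|k\|^{-2}$.

Rescale $k$ by $\sqrt t$ and integrate by parts. For $t\ge1$ this gives $|p_t|\le Ct^{-d/2}(1+\|X-tv\|/\sqrt t)^{-2d}$, while $|p_t|\le C\|X\|^{-2d}$ for $t\le1$. As $t,L\to\infty$, dominated convergence gives
\[
(4\pi t)^{d/2}p_t=\hat f(0)e^{-\|X-tv\|^2/(4t)}+o(1).
\]
So the integral over $t$ concentrates within $O(\sqrt{t_0})$ of $t_0=\|X\|/\|v\|$, and
\[
\int_0^\infty p_t\,\mathrm dt=\frac{\hat f(0)+o(1)}{\|v\|}(4\pi t_0)^{-(d-1)/2}=\frac{\hat f(0)+o(1)}2(2\pi\|X\|)^{-(d-1)/2}.
\]
In other words, the positive measures
\[
\nu:=\frac2\chi(2\pi\|X\|)^{(d-1)/2}\sum_yG(y)e^{\mu\cdot y/L}\delta_{(y-x)/L}
\]
satisfy $\int f\,\mathrm d\nu\to\int f$. Fix one strictly positive such $f$, and apply this to $f(Y)(1+\cos(p\cdot Y+\vartheta))$ for all $p$ and $\vartheta$. By L\'evy's continuity theorem, $\nu$ converges vaguely to Lebesgue measure. Lemma \ref{lem:MMS} with $k=\lfloor\epsilon L\rfloor$, followed by $\epsilon\to0$, now gives \eqref{eq:far}, since $\chi=L^2/\kappa$.

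The error in \eqref{eq:far} is uniform, and $\mu$ is the same for all positive multiples of $x$. Hence $\fm(x)=\mu\cdot X$ for $L$ large. This proves that $\fm(x)=(1+o(1))\|x\|/L$. By the asymptotics of $\mathbb G$, \eqref{eq:far} gives \eqref{eq:main} for $|x|\ge TL$, provided $T$ and $L$ are large enough in terms of $\varepsilon$. For $n_0\le|x|\le TL$, \eqref{eq:main} follows from Proposition \ref{prop:limit} and the continuity of $\mathcal F$. \qed

\end{document}
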